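\documentclass[11pt]{amsart}
\usepackage{mathtools,amssymb,esint}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks[2]
\title{Gradient potential estimates for $k$-Hessian equations up to the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $2\le k\le n$. We extend the pointwise Wolff-potential bound for the
gradient of a weak $k$-convex function up to the boundary of a uniformly
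$(k-1)$-convex domain. The extension contains a second potential, built on
parabolic caps. We also prove a rearrangement estimate for the gradient in
the Dirichlet problem and show that it is attained, up to a constant, at
every scale. In particular, solutions of $F_k[u]=f$ with $C^2$ boundary
data are globally Lipschitz when $f\in L^{\frac{n+1}2,\frac{n+1}{2n}}$.
Both Lorentz indices are optimal.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the size of the gradient of a weak $k$-convex function
near the boundary. Such a function $u$ carries the Hessian measure $F_k[u]$
of Trudinger--Wang \cite{TW1,TW2}, which equals $\sigma_k(D^2u)\,dx$ when
$u$ is smooth. The values of $u$ are controlled by a Wolff potential of
this measure, by work of Labutin \cite{Lab} and Phuc--Verbitsky \cite{PV}.

Liu--Ma--Zang \cite{LMZ} and He \cite{He} independently proved the
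corresponding interior estimate for the gradient. In the form of
\cite[Theorem~1.2]{LMZ}, it says the following. Let $2\le k<n$, let $u$ be
$k$-convex near $\overline{B_R(x_0)}$, and let $\mu=F_k[u]$. If $x_0$ is a
Lebesgue point of $Du$, then
\begin{equation}\label{eq:interior}
 |Du(x_0)|\le\frac CR\fint_{B_R(x_0)}|u|+C\W_k^R[\mu](x_0),\qquad
 \W_k^R[\mu](x)=\int_0^R\Big(\frac{\mu(B_t(x))}{t^{n-k}}\Big)^{1/k}\frac{dt}t,
\end{equation}
with $C=C(n,k)$. For $k=n$ this follows from convexity. One consequence is
interior Lipschitz regularity for densities in $L^{n/k,1/k}$.

Estimate \eqref{eq:interior} fails at the boundary. The last example in the
appendix of \cite{LMZ} is a sequence of solutions in a ball with zero
boundary values. Their heights and Wolff potentials tend to zero, and so do
the $L^{(n+1)/2}$ norms of their densities, but their normal derivatives
blow up. Several global results are known. He \cite[Proposition~2.1]{He}
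bounds $\|Du\|_{L^1(\Omega)}$ for finite measures and continuous boundary
data. Ma--Wang \cite{MW}, in a problem with a gradient source, obtain a
global Wolff bound for compactly supported measures, with constants
depending on the support. Lyu \cite{Lyu} proves global second-derivative
estimates for bounded positive densities, and Savin--Zhang \cite{SZ} treat
Monge--Amp\`ere densities comparable to a negative power of the distance to
the boundary.

Here we find a boundary term which makes \eqref{eq:interior} valid for balls
that cross the boundary, with no restriction on the measure. We then
determine the optimal global bound for the gradient in terms of the
rearrangement of the data.

\subsection{Main results}
Let $\Gamma_k$ be the cone of symmetric matrices with $\sigma_j>0$ for
$1\le j\le k$. For an open set $G$, the class $\Phi_k(G)$ consists of the
upper semicontinuous $u:G\to[-\infty,\infty)$, not identically $-\infty$ on
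any component, such that every $C^2$ function touching $u$ from above has
Hessian in $\overline{\Gamma_k}$ at the contact point.

Throughout, $2\le k\le n$ and $\Omega\subset\R^n$ is a smooth bounded
uniformly $(k-1)$-convex domain. This means that
$\sigma_1,\dots,\sigma_{k-1}$ of the principal curvatures of
$\partial\Omega$ are positive. After a dilation we assume
$\operatorname{diam}\Omega\le1$. We write
$d(x)=\operatorname{dist}(x,\partial\Omega)$ and
$\|\varphi\|=\|\varphi\|_{C^2(\overline\Omega)}$. Measures are extended by
zero. The constants $c,C>0$ depend only on $n,k,\Omega$ unless stated
otherwise.

For $x\in\Omega$ and $0<H\le1$, consider the parabolic cap
\[
 Q_H(x)=\{z\in\Omega: d(z)\le H,\ |z-x|^2\le H\}.
\]
For $H\le r\le\sqrt H$ put
\[
 A_H(r)=\sup_{z\in\R^n}\int_H^{2r}
 \Big(\frac{H\,\mu(Q_H(x)\cap B_t(z))}{t^{n+1-2k}}\Big)^{1/k}\frac{dt}t .
\]
The \emph{boundary potential} is
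\begin{equation}\label{eq:B}
 \B_k^R[\mu](x)=\inf_{H\le r_H\le\sqrt H}
 \Big\{\max_H\frac{A_H(r_H)}{r_H^2}+\sum_H\frac{A_H(r_H)}{H}\Big\}.
\end{equation}
Here $H$ runs over those of the numbers $R,R/2,R/4,\dots$ that exceed
$d(x)$, and one radius $r_H$ is chosen for each $H$. We set
$\B_k^R[\mu](x)=0$ if $R\le d(x)$.

\begin{theorem}\label{thm:main}
Let $x_0\in\Omega$, $0<R\le1$, and $\varphi\in C^2(\overline\Omega)$.
Suppose that $u\in\Phi_k(\Omega\cap B_R(x_0))$ tends to $\varphi(\xi)$ at
every $\xi\in\partial\Omega\cap B_R(x_0)$, and set $\mu=F_k[u]$. If $x_0$ is
a Lebesgue point of $Du$, then
\begin{equation}\label{eq:main}
 |Du(x_0)|\le\frac C{\ell^{n+1}}\int_{\Omega\cap B_R(x_0)}|u-\varphi|
 +C\|\varphi\|+C\W_k^R[\mu](x_0)+C\B_k^R[\mu](x_0),
\end{equation}
where $\ell=\min\{R,\max\{d(x_0),R^2\}\}$.
\end{theorem}

\begin{remark}
If $B_R(x_0)\subset\Omega$, then $\ell=R$, the boundary potential vanishes,
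and $\varphi=0$ is allowed. So \eqref{eq:main} reduces to
\eqref{eq:interior}, which is an ingredient of our proof. In general
$\ell\ge R^2$, however close $x_0$ is to $\partial\Omega$. The measure may
be singular and $u$ may be unbounded. When $2k>n+1$, the choice
$r_H=\sqrt H$ gives the simpler bound
\[
 \B_k^R[\mu](x)\le C\sum_H\Big(\frac{\mu(Q_H(x))}{H^{(n-1)/2}}\Big)^{1/k}.
\]
Smaller radii are used to reach the optimal Lorentz index below.
\end{remark}

Let $f^*$ denote the decreasing rearrangement of $|f|$, and let
$f^{**}(t)=t^{-1}\int_0^tf^*$. Set
\[
 q_*=\frac{n+1}2,\qquad \gamma=1-\frac1{q_*}=\frac{n-1}{n+1},\qquad
 s=\frac1{1+\gamma}=\frac{n+1}{2n}.
\]
For a finite measure $\mu=f\,dx+\mu_{\rm sing}$ on $\Omega$ define
\begin{gather*}
 m_\mu(V)=\sup_{|E|\le V}\mu(E)=\mu_{\rm sing}(\Omega)+Vf^{**}(V),\\
 \Psi_\mu(t)=\Big[\int_t^\infty\Big(\frac{m_\mu(V)}{V^\gamma}\Big)^{s}
 \frac{dV}V\Big]^{1/(ks)}.
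\end{gather*}

\begin{theorem}\label{thm:rearr}
Let $\varphi\in C^2(\overline\Omega)$. Suppose that $u\in\Phi_k(\Omega)$
tends to $\varphi$ at every boundary point and that $\mu=F_k[u]$ is finite.
Then
\begin{equation}\label{eq:rearr}
 |Du|^{**}(t)\le C\|\varphi\|+C\Psi_\mu(t),\qquad 0<t\le|\Omega|.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:spaces}
Under the assumptions of Theorem~\ref{thm:rearr}, the following hold.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item For $p=k(n+1)/(n-1)$, we have
$\|Du\|_{L^{p,\infty}(\Omega)}\le C\|\varphi\|+C\mu(\Omega)^{1/k}$.
\item If $\mu=f\,dx$, $1<q<q_*$, and $p=k(n+1)q/(n+1-2q)$, then
\[
 \|Du\|_{L^p(\Omega)}\le C_q\big(\|\varphi\|+\|f\|_{L^q(\Omega)}^{1/k}\big).
\]
\item If $\mu=f\,dx$, then
\[
 \|Du\|_{L^\infty(\Omega)}\le C\|\varphi\|
 +C\|f\|_{L^{\frac{n+1}2,\frac{n+1}{2n}}(\Omega)}^{1/k}.
\]
In particular, $u$ is Lipschitz on $\overline\Omega$ if $f\in L^q(\Omega)$
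for some $q>(n+1)/2$.
\end{enumerate}
\end{corollary}

The condition in (iii) does not depend on $k$, unlike the interior
condition $f\in L^{n/k,1/k}$. The two potentials in \eqref{eq:main} are also
bounded under this condition (Corollary~\ref{cor:Bbound}), so (iii) has a
local version at the boundary.

Estimate \eqref{eq:rearr} can be reversed for every rearrangement and every
$t$.

\begin{theorem}\label{thm:sharp}
Let $0\le g\in L^\infty(\Omega)$ and $0<t\le|\Omega|$. There is $f\ge0$ with
$f^*\le g^*$ such that the solution of $F_k[u]=f$ in $\Omega$, $u=0$ on
$\partial\Omega$, satisfies
\[
 |Du|^{**}(t)\ge c\,\Psi_{g}(t)\qquad\text{and}\qquad
 \sup_\Omega\frac{|u|}d\ge c\,\Psi_g(t).
\]
Consequently the exponents $p$ in Corollary~\ref{cor:spaces} cannot be
increased. Moreover, for every $\sigma>(n+1)/(2n)$ there is
$f\in L^{q_*,\sigma}(\Omega)$ whose solution is continuous on
$\overline\Omega$ but not Lipschitz.
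\end{theorem}

Thus, for $\varphi=0$, the supremum of $|Du|^{**}(t)$ over all $f$ with
$f^*\le g^*$ is comparable to $\Psi_g(t)$. We do not claim a pointwise lower
bound matching \eqref{eq:main}. None holds even in the interior, since
$u=|x|$ has bounded gradient and unbounded Wolff potential; see \cite{He}.

\subsection{Proof strategy and organization}
By \eqref{eq:interior}, it is enough to control averages of $|u-\varphi|/d$.
We do this with a subsolution. The layer $\{d\approx H\}$ is covered by flat
ellipsoids of thickness $H$ and width $r_H$. On each of them we solve a
Dirichlet problem, whose solution has depth about $A_H(r_H)$ away from the
mass. Cutting these solutions off creates two errors. The tangential error
$A_H/r_H^2$ is absorbed by one multiple of a defining function, for all
layers at once. The normal error $A_H/H^2$ is absorbed by a convex function
of the height, which raises the boundary slope by $A_H/H$. This explains the
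maximum and the sum in \eqref{eq:B}.

Several techniques are borrowed. The estimate in flat domains combines
Alexandrov reflection with a decomposition into annuli as in \cite{Lab}.
The localization is a growth argument of Domar's type \cite{Dom}.
Theorem~\ref{thm:rearr} uses the mass comparison of Bedford--Taylor
\cite{BT}, in its Hessian form \cite{TW1}, and a level-set iteration in the
manner of De Giorgi and Ko\l odziej \cite{Kol}. Potentials defined by
optimizing the shape of a box appear for the parabolic $p$-Laplacian in
\cite{LSS}.

Theorem~\ref{thm:main} is proved in Section~\ref{sec:pointwise}.
Section~\ref{sec:consequences} gives Theorem~\ref{thm:rearr} and
Corollary~\ref{cor:spaces}. The appendix proves Theorem~\ref{thm:sharp}.

\section{The pointwise gradient estimate}\label{sec:pointwise}

\subsection{Preliminaries}
The assumption on $\Omega$ provides a defining function with Hessian in
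$\Gamma_k$ on $\overline\Omega$; see \cite{CNS} and \cite[Section~5]{HL}.
After multiplying it by a constant, we have $\rho\in C^2(\R^n)$ with bounded
first and second derivatives, $\Omega=\{\rho<0\}$, $D\rho\ne0$ on
$\partial\Omega$, and
\begin{equation}\label{eq:rho}
 D^2\rho-3I\in\Gamma_k,\qquad d\le-\rho\le(M-2)\,d\qquad\text{on }\overline\Omega,
\end{equation}
for a fixed $M=M(\Omega)\ge3$. Given $\varphi$, fix $K=C\|\varphi\|$ such that
both functions $K\rho\pm\varphi$ belong to $\Phi_k(\Omega)$.

We use the following known facts.

\begin{lemma}\label{lem:tools}
Let $G$ be a bounded open set.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item \textup{(\cite{TW1,TW2})} Functions in $\Phi_k(G)$ are subharmonic and
lie in $W^{1,1}_{\rm loc}$. The class is closed under sums and maxima, and
$F_k[a+b]\ge F_k[a]+F_k[b]$. Radial mollifications of $u\in\Phi_k(G)$ are
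$k$-convex and decrease to $u$. If $u_j\to u$ in $L^1_{\rm loc}$ within
$\Phi_k(G)$, then $F_k[u_j]\to F_k[u]$ weakly.
\item \textup{(\cite{TW1})} Let $a,b\in\Phi_k(G)\cap C(\overline G)$ with
$a\ge b$ on $\partial G$. Then
\[
 F_k[b](\{a<b\})\le F_k[a](\{a<b\}).
\]
If also $F_k[b]\ge F_k[a]$, then $a\ge b$ in $G$.
\item \textup{(\cite{Tru,TW2})} On a smooth uniformly $(k-1)$-convex domain,
the Dirichlet problem for $F_k[u]=f$ with continuous boundary values has a
unique $k$-convex solution continuous up to the boundary, provided
$0\le f\in L^q$ for some $q>\max\{1,n/(2k)\}$.
\item \textup{(\cite[Corollary~3.4]{TW2})} If $U\in\Phi_k(B_t(z))$ is
continuous up to the boundary and $F_k[U]=0$, then
$|U(z)|\le C(n)\fint_{B_t(z)}|U|$.
\end{enumerate}
\end{lemma}

Let $D$ be a bounded convex open set and let $\nu$ have bounded density.
Then $F_k[z]=\nu$ in $D$ has a continuous solution vanishing on
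$\partial D$. To see this, solve the problem on smooth uniformly convex
domains $D_j\uparrow D$. Let $\psi$ be the convex solution of
$\det D^2\psi=\Lambda$ in $D$ with zero boundary values, which is smooth
inside \cite{CY}. For large $\Lambda$ we have $F_k[\psi]\ge\nu$. Hence
$\psi\le z_j\le0$, and $0\le z_j-z_i\le\sup_{\partial D_j}|\psi|$ in $D_j$
for $i>j$. So the $z_j$ converge to the required solution. We write
$\G_D\nu=-z\ge0$. By comparison, $\G_D\nu$ is increasing in $D$ and in
$\nu$, and subadditive in $\nu$.

The mass comparison in Lemma~\ref{lem:tools}(ii) is needed for unbounded
functions in the following weaker form.

\begin{lemma}\label{lem:mass}
Let $u\in\Phi_k(\Omega)$ have finite Hessian measure $\mu$, and let
$b\in\Phi_k(\Omega)\cap C(\overline\Omega)$. If $\liminf(u-b)\ge0$ at
$\partial\Omega$, then
\[
 F_k[b](\{u<b\})\le m_\mu(|\{u<b\}|).
\]
\end{lemma}

\begin{proof}
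Write $\mu=f\,dx+\mu_{\rm sing}$. Let $u_j$ be mollifications of $u$ and
$f_j=\sigma_k(D^2u_j)$. We first show that $f_j\to f$ almost everywhere.
Since $k\ge2$, we have $|D^2u_j|\le\Delta u_j$, so $D^2u$ is a Radon measure.
For almost every $x$ there is a matrix $A$ with
$|D^2u-A\,dy|(B_r(x))=o(r^n)$. At such a point $f_j(x)\to\sigma_k(A)$. By
Poincar\'e's inequality, the functions $r^{-2}u(x+ry)$, minus suitable affine
functions, converge to $\frac12A[y,y]$ in $L^1(B_2)$. Weak continuity gives
$\mu(B_r(x))/|B_r|\to\sigma_k(A)$. Thus $\sigma_k(A)=f(x)$ almost everywhere.

For $\delta>0$, the set $G=\{u<b-\delta\}$ is open and relatively compact in
$\Omega$. Since $(f_j-f)^+=f_j-\min\{f_j,f\}$,
\[
 \limsup_j\int_{\overline G}(f_j-f)^+\le\mu(\overline G)-\int_{\overline G}f
 \le\mu_{\rm sing}(\Omega).
\]
The sets $G_j=\{u_j<b-\delta\}$ increase to $G$, and
$F_k[b](G_j)\le\int_Gf_j$ by Lemma~\ref{lem:tools}(ii). Hence
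$F_k[b](G)\le\int_Gf+\mu_{\rm sing}(\Omega)\le m_\mu(|G|)$. Let $\delta\to0$.
\end{proof}

\subsection{A potential estimate in flat domains}
The next estimate has the form of the usual Wolff bound at scales below the
thickness of the domain. At larger scales it gains a factor $(h/t)^{1/k}$.

\begin{proposition}\label{prop:flat}
Let $D$ be a convex open set of diameter at most $r$, contained in a slab of
width $h$. Let $\nu$ be a measure on $D$ with bounded density. Then, for
$x\in D$,
\begin{equation}\label{eq:flat}
 \G_D\nu(x)\le C(n,k)\int_0^{2r}
 \Big(\frac{\min\{t,h\}\,\nu(B_t(x))}{t^{n+1-2k}}\Big)^{1/k}\frac{dt}t.
\end{equation}
\end{proposition}

\begin{proof}
We may assume $h\le r$ and $D\subset\{0<x_n<h\}$. Write $x=(x',x_n)$. We
treat two geometries together:
\begin{enumerate}
\item[(a)] $S=\R^n$, $[x]=|x|$, and $h_t=t$;
\item[(b)] $S=\{0<x_n<h\}$, $[x]=|x'|$, and $h_t=h$.
\end{enumerate}
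In both cases let $D_t(p)=\{y\in S:[y-p]<t\}$.

\smallskip\noindent\emph{Step 1.}
Let $\nu'$ have bounded density, vanish outside $D_t(p)$, and have mass $N$.
Put $D'=D_{24t}(p)$. We claim that
\begin{equation}\label{eq:off}
 \G_{D'}\nu'(x)\le C\big(h_tNt^{2k-1-n}\big)^{1/k}
 \qquad\text{if }x\in D',\ [x-p]\ge3t.
\end{equation}
Set $z=-\G_{D'}\nu'$ and $\alpha=-z(x)$, and assume $\alpha>0$. Consider the
disc $\Delta=\{y:|y'-p'|\le t,\ y_n=a\}$, where $a=p_n$ in case (a) and
$a=x_n$ in case (b).

For $y\in\Delta$, let $\Pi$ be the perpendicular bisector of $x$ and $y$. In
case (b) it is vertical. The point $p$ lies on the same side as $y$, at
distance
\[
 \frac{[x-p]^2-[y-p]^2}{2[x-y]}\ge\frac{[x-p]-[y-p]}2\ge t
\]
from $\Pi$. Let $D^+$ be the part of $D'$ on the side of $x$. Then $F_k[z]=0$
in $D^+$, and the mirror image of $D^+$ lies in $D'$. The reflection of $z$
is $k$-convex in $D^+$ and is at most $z$ on $\partial D^+$. Comparison gives
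$z(y)\le z(x)$. Thus $z\le-\alpha$ on $\Delta$.

For $0<\eta\le h_t$, the convex function
\[
 b(y)=\frac\alpha{1202}\Big(\frac{|y'-p'|^2}{t^2}
 +\frac{\sqrt{(y_n-a)^2+\eta^2}}{h_t}-601\Big)
\]
takes values in $[-\alpha/2,0]$ on $D'$. For small $\eta$, the set $\{z<b\}$
contains $\{|y'-p'|\le t,\ |y_n-a|\le\eta\}$. Also
$\sigma_k(D^2b)\ge c(\alpha/t^2)^{k-1}b_{nn}$, and the integral of $b_{nn}$
over $|y_n-a|\le\eta$ is $c\alpha/h_t$. Lemma~\ref{lem:tools}(ii) gives
$N\ge c\alpha^kt^{n+1-2k}/h_t$, which is \eqref{eq:off}.

\smallskip\noindent\emph{Step 2.}
Fix $x\in D$ and abbreviate $D_t=D_t(x)$. Set
\[
 g(t)=\G_{D_{3t}}(\nu|_{D_t})(x),\qquad
 e(t)=\big(h_t\,\nu(D_{2t})\,t^{2k-1-n}\big)^{1/k}.
\]
We show that
\begin{equation}\label{eq:recursion}
 g(2t)\le g(t)+Ce(t).
\end{equation}
By \eqref{eq:off}, the function $\G_{D_{6t}}(\nu|_{D_t})$ is at most $Ce(t)$
where $[y-x]=3t$. It vanishes on the rest of $\partial D_{3t}$. By
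comparison, its value at $x$ is at most $g(t)+Ce(t)$.

Next split $\nu|_{D_{2t}\setminus D_t}$ into at most $C(n)$ pieces carried by
sets $D_{t/3}(p)$ with $t\le[p-x]\le2t$. Since $D_{6t}\subset D_{8t}(p)$,
estimate \eqref{eq:off} with radius $t/3$ bounds the contribution of each
piece at $x$ by $Ce(t)$. Subadditivity gives \eqref{eq:recursion}.

\smallskip\noindent\emph{Step 3.}
Write $g_a,g_b$ for the two versions of $g$. Comparison with a quadratic
polynomial shows that $g_a(t)\to0$ as $t\to0$. In case (b) we have
$D_t\subset B_{2t}(x)$ for $t\ge h$, so $g_b(h)\le g_a(2h)$. Choose $j\ge0$
with $r\le2^jh<2r$; then $\G_D\nu(x)\le g_b(2^jh)$. Sum
\eqref{eq:recursion} over dyadic scales, in case (a) up to $2h$ and in case
(b) from $h$ to $2^jh$. This gives \eqref{eq:flat} with upper limit $8r$.
Since $\nu(B_t(x))$ is constant for $t\ge r$, the upper limit can be
replaced by $2r$.
\end{proof}

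\subsection{Construction of a subsolution}
We use one of the two height functions
\[
 \tau=-\rho\qquad\text{or}\qquad\tau=-\rho+|\cdot-x_0|^2+d(x_0),\quad x_0\in\Omega.
\]
In both cases $|D^2\tau|\le C$ in $\R^n$. On $\overline\Omega$ we have
\begin{equation}\label{eq:tau}
 \tau\ge d,\qquad -D^2\tau-I\in\Gamma_k,\qquad |D\tau|\le C,\qquad
 |D\tau|\ge c\ \text{ where }\tau\le c.
\end{equation}
Fix $0<R\le1$ and let $\HH=\{2^{-j}R:j\ge0\}$. Let $\nu$ have bounded density
and compact support in $\Omega\cap\{\tau\le MR\}$. Let $\nu_R$ be its
restriction to $\{\tau>R/2\}$. For the other $H\in\HH$, let $\nu_H$ be its
restriction to $\{H/2<\tau\le H\}$. Only finitely many $\nu_H$ are nonzero.
Given radii $r_H\in[H,\sqrt H]$, put
\[
 a_H=\sup_z\int_H^{2r_H}\Big(\frac{H\nu_H(B_t(z))}{t^{n+1-2k}}\Big)^{1/k}\frac{dt}t,
 \qquad
 P_H(z)=\int_0^H\Big(\frac{\nu_H(B_t(z))}{t^{n-2k}}\Big)^{1/k}\frac{dt}t.
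\]
The part $H\le t\le2H$ of the first integral shows that
\begin{equation}\label{eq:ballmass}
 \big(\nu_H(B_H(z))H^{2k-n}\big)^{1/k}\le Ca_H\qquad\text{for all }z.
\end{equation}

\begin{proposition}\label{prop:sub}
There is $C_0=C_0(n,k,\Omega)$ with the following property. If
$\Lambda\ge C_0\max_Ha_H/r_H^2$, then there is
$w\in\Phi_k(\Omega)\cap C(\overline\Omega)$ with $F_k[w]\ge\nu$ and
\begin{equation}\label{eq:sub}
 0\le-w-\Lambda\tau\le C\tau\sum_H\frac{a_H}H
 +C\sum_{\tau/(2M)\le H\le4\tau}P_H\qquad\text{in }\Omega.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1.}
Fix $H$ with $\nu_H\ne0$ and write $r=r_H$. Define
\[
 q_p(\xi)=\frac{|\xi|^2}{r^2}+\frac{(D\tau(p)\cdot\xi)^2}{H^2},\qquad
 E_p(\theta)=\{z:q_p(z-p)<\theta^2\}.
\]
If $|z-p|\le r$, then $|D\tau(z)-D\tau(p)|\le Cr$. Since $r^2/H^2\le r^{-2}$,
\begin{equation}\label{eq:slow}
 C^{-1}q_p\le q_z\le Cq_p\qquad\text{for }|z-p|\le r.
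\end{equation}
Let $p\in\supp\nu_H$. On $E_p(\theta)$ we have
$|\tau-\tau(p)|\le\theta H+C\theta^2r^2$. As $r^2\le H$, we can fix
$\theta=\theta(n,k,\Omega)\le1/2$ so that
\begin{equation}\label{eq:height}
 H/4\le\tau\le2MH\qquad\text{on }E_p(\theta).
\end{equation}
The ellipsoid $E_p(\theta)$ has diameter at most $r$ and lies in a slab of
width $CH$. For small $H$ the last fact follows from \eqref{eq:tau}, and for
$H\ge c$ it is trivial.

Choose a maximal family of points $p\in\supp\nu_H$ for which the ellipsoids
$E_p(c\theta)$ are disjoint, with $c$ small. By \eqref{eq:slow}, the
$E_p(\theta/4)$ cover $\supp\nu_H$. By \eqref{eq:slow} and a comparison of
volumes, the $E_p(\theta)$ have bounded overlap. By \eqref{eq:height}, the
overlap stays bounded when all $H$ are taken together. Write
$\nu_H=\sum_p\nu_p$, with $\nu_p$ carried by $E_p(\theta/4)$.

\smallskip\noindent\emph{Step 2.}
Let $z_p=-\G_{E_p(\theta)}\nu_p$. Proposition~\ref{prop:flat} gives
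\begin{equation}\label{eq:zp}
 0\le-z_p\le Ca_H+CP_H\qquad\text{in }E_p(\theta).
\end{equation}
Since $q_p(\xi)\le C|\xi|^2/H^2$, points outside $E_p(\theta/2)$ are at
distance at least $cH$ from $\supp\nu_p$. At such points
Proposition~\ref{prop:flat} and \eqref{eq:ballmass} give $-z_p\le Ca_H$.
Hence, for a large constant $C_1$, the quadratic polynomial
\[
 \pi_p(z)=C_1a_H\big(q_p(z-p)-\theta^2/2\big)
\]
is smaller than $z_p$ on $\partial E_p(\theta/2)$. It is positive near
$\partial E_p(\theta)$. Define
\[
 \tilde z_p=\begin{cases}
 z_p&\text{in }E_p(\theta/2),\\
 \max\{z_p,\pi_p\}&\text{in }E_p(\theta)\setminus E_p(\theta/2),\\
 \pi_p&\text{elsewhere}.\end{cases}
\]
This function is continuous and $k$-convex in $\R^n$, and
$F_k[\tilde z_p]\ge\nu_p$. The difference $\tilde z_p-\pi_p$ has compact
support in $E_p(\theta)$, where
\begin{equation}\label{eq:bump}
 z_p\le\tilde z_p-\pi_p\le C_1a_H.
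\end{equation}

\smallskip\noindent\emph{Step 3.}
Set
\[
 w_0=-\Lambda\tau-C_2\sum_Ha_H\frac{\tau}{\tau+H},\qquad
 w=w_0+\sum_{H,p}(\tilde z_p-\pi_p).
\]
The function $\tau\mapsto-\tau/(\tau+H)$ is decreasing, with second
derivative $2H/(\tau+H)^3$. So \eqref{eq:tau} gives
\[
 D^2w_0-\Lambda I-C_2\sum_H\frac{2a_HH}{(\tau+H)^3}D\tau\otimes D\tau
 \in\overline{\Gamma_k}.
\]
On $E_p(\theta)$ we have $H/(\tau+H)^3\ge cH^{-2}$ by \eqref{eq:height}, and
\eqref{eq:slow} gives
\[
 D^2\pi_p\le Ca_H\big(r_H^{-2}I+H^{-2}D\tau\otimes D\tau\big).
\]
Fix $z\in\Omega$, and let $\mathcal I$ index the boundedly many ellipsoids
$E_p(\theta)$ that contain $z$. If $C_0$ and $C_2$ are large, then
$w_0-\sum_{\mathcal I}\pi_p$ is $k$-convex near $z$. Near $z$,
\[
 w=\Big(w_0-\sum_{\mathcal I}\pi_p\Big)+\sum_{\mathcal I}\tilde z_p .
\]
Thus $w$ is $k$-convex and $F_k[w]\ge\sum_{\mathcal I}\nu_p=\nu$ there.

On $E_p(\theta)$ we have $\tau/(\tau+H)\ge1/5$. So \eqref{eq:bump} gives
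$w\le-\Lambda\tau$ once $C_2$ is large. The other inequality in
\eqref{eq:sub} follows from \eqref{eq:height}--\eqref{eq:bump} and
$\tau/(\tau+H)\le\tau/H$.
\end{proof}

\subsection{Proof of the main estimate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $d_0=d(x_0)$. If $d_0\ge R^2/8$, apply \eqref{eq:interior} to
$u-\varphi(x_0)$ on the ball of radius $\frac12\min\{R,d_0\}\ge\ell/16$.
This gives \eqref{eq:main}.

Assume from now on that $d_0<R^2/8$, so that $\ell=R^2$. Put
$B=B_{d_0/2}(x_0)$. By \eqref{eq:interior} on $B$, it suffices to prove
\begin{equation}\label{eq:goal}
 \frac1{d_0}\fint_B|u-\varphi|\le\frac C{R^{2n+2}}\int_{\Omega\cap B_R(x_0)}|u-\varphi|
 +C\|\varphi\|+C\B_k^R[\mu](x_0).
\end{equation}
Fix radii $r_H$ as in \eqref{eq:B}.

\smallskip\noindent\emph{Step 1.}
Let $\omega>0$. For small $\varepsilon>0$, the set
$G=\{\rho<-\varepsilon\}\cap B_{R/2}(x_0)$ contains $\overline B$. By the
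boundary condition, we can choose $\varepsilon$ so that the mollifications
$u_j$ of $u$ satisfy $|u_j-\varphi|\le\omega$ on
$\overline G\cap\{\rho=-\varepsilon\}$ for large $j$.

Take $\tau=-\rho+|\cdot-x_0|^2+d_0$ and $\nu=F_k[u_j]|_G$. On $\overline G$
we have $d\le R$ and $d_0<\tau\le MR$. Hence $\nu_H=0$ for $H\le d_0$. For
the remaining $H$, the measure $\nu_H$ is carried by the compact set
$F=\overline G\cap Q_H(x_0)$. If $z_j\to z$, weak convergence gives
\[
 \limsup_jF_k[u_j](F\cap B_t(z_j))\le\mu\big(F\cap\overline{B_t(z)}\big).
\]
Applying this to near-maximizers in the definition of $a_H$ and using
Fatou's lemma, we obtain
\begin{equation}\label{eq:usc}
 \limsup_{j\to\infty}a_H\le A_H(r_H).
\end{equation}

Let $w\le0$ be given by Proposition~\ref{prop:sub} with
$\Lambda=C_0\max_Ha_H/r_H^2$. On $B$ we have $\tau\approx d_0$, so only
values $H\approx d_0$ occur in the last sum in \eqref{eq:sub}. For these,
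Jensen's inequality, Fubini's theorem and \eqref{eq:ballmass} give
\[
 \fint_BP_H\le C\int_0^H
 \Big(\frac{\nu_H(B_{d_0+H}(x_0))\,t^{2k}}{d_0^n}\Big)^{1/k}\frac{dt}t\le Ca_H.
\]
Therefore
\begin{equation}\label{eq:wavg}
 \frac1{d_0}\fint_B|w|\le C\max_H\frac{a_H}{r_H^2}+C\sum_H\frac{a_H}H.
\end{equation}

\smallskip\noindent\emph{Step 2.}
Let $v$ be either of the functions
\[
 v_1=\varphi+K\rho+w-u_j-\omega,\qquad v_2=u_j-\varphi+K\rho-\omega.
\]
Then $v\le0$ on $\overline G\cap\{\rho=-\varepsilon\}$. We claim that for
$z\in G$,
\begin{align}
 v(z)&\le\frac{-\rho(z)-\varepsilon}{t^2}\sup_{G\cap B_t(z)}v^+
 &&\text{if }B_t(z)\subset B_{R/2}(x_0),\label{eq:decay}\\
 v(z)&\le C\fint_{B_t(z)}|u_j-\varphi|+Ct^2\|\varphi\|
 &&\text{if }B_t(z)\subset G.\label{eq:mean}
\end{align}
For \eqref{eq:decay}, call the supremum $S$. The function
$b=St^{-2}(\rho+\varepsilon-|\cdot-z|^2)$ is $k$-convex by \eqref{eq:rho},
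and $v+b\le0$ on $\partial(G\cap B_t(z))$. The inequality persists inside.
For $v_1$ this is because $F_k[\varphi+K\rho+w+b]\ge F_k[u_j]$ in $G$. For
$v_2$ it is because $v_2+b$ is subharmonic. Evaluating at $z$ gives
\eqref{eq:decay}.

For \eqref{eq:mean}, let $l$ be the affine function tangent to $\varphi$ at
$z$. The mean value inequality for $u_j-l$ settles the case of $v_2$. For
$v_1$, solve $F_k[U]=0$ in $B_{t/2}(z)$ with boundary values $u_j-l$.
Comparison gives $U+w\le u_j-l$, hence $v_1(z)\le-U(z)$. It also gives
\[
 u_j-l\le U\le\sup_{B_{t/2}(z)}(u_j-l)\le C\fint_{B_t(z)}|u_j-l|.
\]
Now \eqref{eq:mean} follows from Lemma~\ref{lem:tools}(iv).

\smallskip\noindent\emph{Step 3.}
Put $X=\int_G|u_j-\varphi|$ and $t(z)=\frac12(R/2-|z-x_0|)$. Suppose that
$t(z)^{2n}v(z)$ has a positive maximum over $\overline G$, at a point $z$.
Then $z\in G$. Write $t=t(z)$. On $B_t(z)$ we have $t(\cdot)\ge t/2$, so
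$v\le4^nv(z)$ in $G\cap B_t(z)$. By \eqref{eq:decay},
$-\rho(z)-\varepsilon\ge4^{-n}t^2$, and thus $B_{ct^2}(z)\subset G$. By
\eqref{eq:mean},
\[
 t^{2n}v(z)\le CX+CR^{2n+4}\|\varphi\|.
\]
In every case, then, $v\le CR^{-2n}X+CR^4\|\varphi\|$ on
$G\cap B_{R/4}(x_0)$. Apply \eqref{eq:decay} again, with $z\in B$ and
$t=R/8$. Using the result for both $v_1$ and $v_2$, we find
\[
 |u_j-\varphi|\le\omega+|w|+C\big(R^{-2n-2}X+\|\varphi\|\big)d_0
 \qquad\text{on }B.
\]
Average over $B$ and use \eqref{eq:wavg}. Let $j\to\infty$, using
\eqref{eq:usc}, and then let $\omega\to0$. Taking the infimum over the radii
proves \eqref{eq:goal}.
\end{proof}

\section{Regularity consequences}\label{sec:consequences}

In this section $\mu$ is finite, $m=m_\mu$, and $\Psi=\Psi_\mu$. The
function $m$ is nondecreasing and concave. Its monotonicity gives
\begin{equation}\label{eq:Psi}
 m(V)\le CV^\gamma\Psi(V)^k,\qquad
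 \Psi(\theta t)\le\theta^{-\gamma/k}\Psi(t)\quad(0<\theta\le1).
\end{equation}
Since $\gamma<k$, it follows that $t^{-1}\int_0^t\Psi\le C\Psi(t)$.

\subsection{Choice of the radii}
Fix $\beta=\beta(n)$ with $(n-2)/n<\beta<\gamma$. For $0<H\le r$ write
$t_H=\min\{t,H\}$ and
\[
 \Theta_H(r)=\int_0^{2r}\Big(\frac{t_H\,m(t_Ht^{n-1})}{t^{n+1-2k}}\Big)^{1/k}\frac{dt}t.
\]
The set $\{d\le MH\}\cap\Omega\cap B_t(z)$ has volume at most $Ct_Ht^{n-1}$.
Hence $A_H(r)\le C\Theta_H(r)$. If $\nu=\mu$ in Proposition~\ref{prop:sub},
then for the same reason
\begin{equation}\label{eq:aTheta}
 a_H+\sup P_H\le C\Theta_H(r_H).
\end{equation}

\begin{lemma}\label{lem:radii}
Suppose that $J=\Psi(0)^{ks}$ is finite and positive, and put
$N=\sup_VV^{-\beta}m(V)$. There is $C_3$ such that, if
$\lambda^{ks}\ge C_3J$, one can choose $r_H\in[H,\sqrt H]$ for $H\in\HH$ with
\[
 \Theta_H(r_H)\le C\lambda r_H^2,\qquad
 \sum_{H\in\HH}\frac{\Theta_H(r_H)}H\le C\lambda^{1-ks}J+CN^{1/k}.
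\]
\end{lemma}

\begin{proof}
Let $\tilde m(V)=\sup_{0<\theta\le1}\theta^{-\beta}m(\theta V)$. Then
$m\le\tilde m\le NV^\beta$, the function $\tilde m$ is nondecreasing, and
$\tilde m(V)/V$ is nonincreasing. In particular $\tilde m$ is continuous.
Since $\tilde m(V)^s\le C\sum_{i\ge0}2^{i\beta s}m(2^{-i}V)^s$ and
$\beta<\gamma$,
\begin{equation}\label{eq:mtilde}
 \int_0^\infty\Big(\frac{\tilde m(V)}{V^\gamma}\Big)^s\frac{dV}V\le CJ,
 \qquad\text{and hence}\qquad
 \sup_V\Big(\frac{\tilde m(V)}{V^\gamma}\Big)^s\le CJ.
\end{equation}

With $V=Hr^{n-1}$, insert the bound $m(W)\le C\tilde m(V)(W/V)^\beta$, valid
for $W\le2^{n-1}V$, into $\Theta_H(r)$. The resulting powers of $t$ inside
the root are $n\beta+2k-n$ for $t<H$, and $(n-1)\beta+2k-1-n$ for $t>H$.
Both are positive. Therefore
\begin{equation}\label{eq:kappa}
 \Theta_H(r)\le Cr^2\kappa_H(r)^{1/k},\qquad
 \kappa_H(r)=\frac{H\,\tilde m(Hr^{n-1})}{r^{n+1}}.
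\end{equation}
At $r=\sqrt H$ we have $\kappa_H=\tilde m(V)V^{-\gamma}$, which is at most
$\lambda^k$ if $C_3$ is large. Let $r_H$ be the least $r\in[H,\sqrt H]$ with
$\kappa_H(r)\le\lambda^k$. The first assertion follows from
\eqref{eq:kappa}.

If $r_H=H$, then \eqref{eq:kappa} gives
$\Theta_H(r_H)/H\le CN^{1/k}H^{1-n(1-\beta)/k}$. Since $n(1-\beta)<2\le k$,
these terms sum to at most $CN^{1/k}$.

If $r_H>H$, then $\kappa_H(r_H)=\lambda^k$. With $V_H=Hr_H^{n-1}$, this reads
$\lambda^kr_H^{2n}=V_H\tilde m(V_H)$. Consequently
\[
 \frac{r_H^2}H=\lambda^{-ks}\Big(\frac{\tilde m(V_H)}{V_H^\gamma}\Big)^s,\qquad
 H=V_H^s\Big(\frac{\lambda^k}{\tilde m(V_H)}\Big)^{1-s}.
\]
The last expression increases with $V_H$, because $s>1/2$, and its quotient
by $V_H$ decreases. So the volumes $V_H$ for distinct $H\in\HH$ differ by a
factor of at least $2$. By \eqref{eq:mtilde}, the sum of
$\lambda r_H^2/H$ over these $H$ is at most $C\lambda^{1-ks}J$.
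\end{proof}

\begin{corollary}\label{cor:Bbound}
For all $x\in\Omega$ and $0<R\le1$,
\[
 \W_k^R[\mu](x)+\B_k^R[\mu](x)\le C\Psi_\mu(0).
\]
\end{corollary}

\begin{proof}
Assume $0<\Psi(0)<\infty$. As $m$ is constant for $V\ge|\Omega|$,
\eqref{eq:Psi} gives $N\le C\Psi(0)^k$. Lemma~\ref{lem:radii} with
$\lambda^{ks}=C_3J$ then bounds $\B_k^R$. For $\W_k^R$, use
$\mu(B_t(x))\le Ct^{n\gamma}\Psi(0)^k$ and
$n\gamma+k-n=k-\frac{2n}{n+1}>0$.
\end{proof}

\subsection{Gradient integrability and boundedness}
Put $\eta=(\gamma-\beta)/k>0$. The next lemma is a lower bound for a Hessian
capacity relative to $\rho$.

\begin{lemma}\label{lem:capacity}
There are constants $y_*\in(0,1]$ and $C_4$ with the following property. Let
$E\subset\Omega$ be compact with $|E|=V>0$, and let $0<y\le y_*$. Then there
is $w\in\Phi_k(\Omega)\cap C(\overline\Omega)$ with
\[
 F_k[w](E)\ge yV^\gamma,\qquad
 \big(1+C_4(y^s+V^\eta)\big)\rho\le w\le\rho.
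\]
\end{lemma}

\begin{proof}
Let $\nu=yV^{\gamma-1}\mathbf 1_E\,dx$, so that
$m_\nu(W)=yV^{\gamma-1}\min\{W,V\}$. For this measure, $J=Cy^s$ and
$N=yV^{\gamma-\beta}$. Take $R=1$ and $\tau=-\rho$. By \eqref{eq:aTheta}, we
can fix $\lambda=\lambda(n,k,\Omega)$ so small that the radii of
Lemma~\ref{lem:radii} satisfy $C_0a_H/r_H^2\le1$. That lemma applies when
$y\le y_*$, for a small $y_*$. Now use Proposition~\ref{prop:sub} with
$\Lambda=1$. By \eqref{eq:sub} and \eqref{eq:aTheta},
\[
 0\le\rho-w\le C|\rho|\sum_H\frac{\Theta_H(r_H)}H\le C(y^s+V^\eta)|\rho|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rearr}]
\emph{Step 1.}
The function $u-\varphi+K\rho$ is subharmonic with zero boundary values, so
$u\le\varphi-K\rho$. Hence
\begin{equation}\label{eq:uv}
 |u-\varphi|\le C(v+\|\varphi\|)\,d,\qquad
 v=\frac{(\varphi+K\rho-u)^+}{|\rho|}.
\end{equation}
Let $\lambda,V>0$, $0<y\le y_*$, and $\epsilon=C_4(y^s+V^\eta)$. We claim that
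\begin{equation}\label{eq:level}
 |\{v>(1+\epsilon)\lambda\}|>V\quad\Longrightarrow\quad
 \lambda^kyV^\gamma\le m(|\{v>\lambda\}|).
\end{equation}
Choose a compact set $E\subset\{v>(1+\epsilon)\lambda\}$ with $|E|=V$. Take
$w$ from Lemma~\ref{lem:capacity}, and put $b=\varphi+K\rho+\lambda w$. Then
$E\subset\{u<b\}\subset\{v>\lambda\}$ and $F_k[b](E)\ge\lambda^kyV^\gamma$.
Lemma~\ref{lem:mass} gives \eqref{eq:level}.

\smallskip\noindent\emph{Step 2.}
We may assume $m>0$; if $\mu=0$, replace $m$ in this step by an arbitrarily
small positive constant. Let $V_j=2^{-j}|\Omega|$ and
$x_j=m(V_j)V_j^{-\gamma}$. Given $0<t<|\Omega|$, choose $i\ge1$ with
$V_i\le t<V_{i-1}$. For $0\le j<i$ define
\[
 \lambda_0^{k}=\frac4{y_*}\Big(\sum_{l<i}x_l^s\Big)^{1/s},\qquad
 y_j=\frac{4x_j}{\lambda_0^k},\qquad
 \lambda_{j+1}=\big(1+C_4(y_j^s+V_{j+1}^\eta)\big)\lambda_j.
\]
Then $y_j\le y_*$ and $\sum_jy_j^s\le1$. It follows that
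$\lambda_i\le C\lambda_0\le C\Psi(t)$.

We show by induction that $|\{v>\lambda_j\}|\le V_j$. This is trivial for
$j=0$. If it held for $j$ and failed for $j+1$, then \eqref{eq:level} would
give
\[
 m(V_j)\ge\lambda_j^ky_jV_{j+1}^\gamma\ge2m(V_j),
\]
which is impossible. Thus $v^*(t)\le\lambda_i\le C\Psi(t)$. By
\eqref{eq:Psi}, also $v^{**}(t)\le C\Psi(t)$.

\smallskip\noindent\emph{Step 3.}
Let $\mathcal M$ be the Hardy--Littlewood maximal operator. Applying
\eqref{eq:interior} on $B_{d(x)/2}(x)$ and using \eqref{eq:uv}, we obtain
\[
 |Du|\le C\|\varphi\|+C\mathcal Mv+C\W_k^1[\mu]\qquad\text{a.e. in }\Omega.
\]
We have $(\mathcal Mv)^*(t)\le Cv^{**}(t)$; see \cite[Chapter~3]{BS}. Likewise
$(\mathcal M\mu)^*(t)\le Cm(t)/t$, by the weak $(1,1)$ inequality applied to
$\mu-\min\{f,f^*(t)\}\,dx$. Split the Wolff potential at the radius
$t^{1/n}$. By \eqref{eq:Psi},
\[
 \W_k^1[\mu]\le Ct^{1/n}(\mathcal M\mu)^{1/k}
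 +C\Psi(t)\int_0^1r^{(n\gamma+k-n)/k}\frac{dr}r.
\]
Since $n\gamma+k-n>0$, the integral converges, and
$t^{1/n}(m(t)/t)^{1/k}\le C\Psi(t)$. Altogether
$|Du|^*(2t)\le C\|\varphi\|+C\Psi(t)$. Integrating and using \eqref{eq:Psi}
proves \eqref{eq:rearr}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spaces}]
The bound $m\le\mu(\Omega)$ gives $\Psi(t)\le C\mu(\Omega)^{1/k}t^{-\gamma/k}$,
which proves (i). If $\mu=f\,dx$, then
$m(V)V^{-\gamma}=V^{1/q_*}f^{**}(V)$. Thus $\Psi(0)^k$ is equivalent to the
$L^{q_*,s}$ quasi-norm of $f$, and (iii) follows by letting $t\to0$. In (ii)
we have $k/p=1/q-1/q_*>0$. Hardy's inequality, with exponent $q/s>1$, gives
\[
 \int_0^\infty\big(t^{1/p}\Psi(t)\big)^{kq}\frac{dt}t
 \le C_q\int_0^\infty\big(V^{1/q}f^{**}(V)\big)^q\frac{dV}V
 \le C_q\|f\|_{L^q}^q.
\]
This bounds $Du$ in $L^{p,kq}$, which embeds in $L^p$ because $kq<p$.
\end{proof}

\setcounter{equation}{0}
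\renewcommand{\theequation}{A.\arabic{equation}}
\renewcommand{\theHequation}{A.\arabic{equation}}
\section*{Appendix. Sharpness}

We distribute the values of $g$ over a sequence of boxes that approach one
boundary point. Their shapes are those selected in Lemma~\ref{lem:radii}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Assume $g\ne0$ and write $m(V)=\int_0^Vg^*$. Let $V_0=V_0(n,k,\Omega)$ be a
small constant, to be fixed in Step~3. The constants in the construction do
not depend on $V_0$ until then. It suffices to treat $t\le V_0$, since
$\Psi_g$ is nonincreasing and $t|Du|^{**}(t)$ is nondecreasing.

\smallskip\noindent\emph{Step 1.}
Let $V_j=2^{-nj}V_0$, and let $i$ be the last index with $V_i\ge t$. Put
$m_j=m(V_j)$ for $0\le j\le i$, and $m_{i+1}=0$. Define
\[
 L^{ks}=\sum_{j\le i}\Big(\frac{m_j}{V_j^\gamma}\Big)^s,\qquad
 \epsilon_j=\Big(\frac{m_j}{L^kV_j^\gamma}\Big)^s,\qquad
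 \delta_j=L\epsilon_j\frac{m_j-m_{j+1}}{m_j}.
\]
Then $\sum\epsilon_j=1$ and $0\le\delta_j\le L\epsilon_j$. Since
$m\le m_0/V_0$ everywhere, $\Psi_g(t)\le C(V_0)L$.

We have $m_j^{s-1}(m_j-m_{j+1})\ge m_j^s-m_{j+1}^s$. Summation by parts,
together with $n\gamma s\ge1/2$, gives
\[
 \sum_{j\le i}\delta_j\ge L^{1-ks}\sum_{j\le i}(m_j^s-m_{j+1}^s)V_j^{-\gamma s}
 \ge(1-2^{-n\gamma s})L\ge\frac L4.
\]
Keep only the indices in $\mathcal J=\{j\le i:\epsilon_j\ge V_j^{1/n}\}$. The
others contribute at most $2V_0^{1/n}L$. So, for small $V_0$,
\begin{equation}\label{eq:deltas}
 L/8\le\sum_{j\in\mathcal J}\delta_j\le L.
\end{equation}

Set $r_j=(\epsilon_jV_j)^{1/(n+1)}$ and $h_j=V_j/r_j^{n-1}$. Then
\[
 r_j^2=\epsilon_jh_j,\qquad m_j=L^k\epsilon_jr_j^{n-1},\qquad
 r_j^{2n}=\frac{V_jm_j}{L^k},\qquad
 h_j=V_j^{1/n}\Big(\frac{L^kV_j}{m_j}\Big)^{1-s}.
\]
Thus $r_j$ decreases, and $h_{j+1}\le h_j/2$ by concavity of $m$. For
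$j\in\mathcal J$ we also have $h_j\le V_0^{1/n}$ and $r_j\le V_0^{1/(n+1)}$.

\smallskip\noindent\emph{Step 2.}
Near a boundary point write $\Omega=\{x_n>\phi(x')\}$, with $\phi(0)=0$ and
$D\phi(0)=0$. In this proof put $\tau=x_n-\phi(x')$. The coordinates
$(x',\tau)$ preserve volume, and $d\le\tau$. Let
$Y=(-\frac12,\frac12)^{n-1}$. For small $V_0$, the open set
\[
 T=\bigcup_{j\in\mathcal J}\{x'\in r_jY,\ 0<\tau<5h_j\}
\]
lies in the coordinate patch, and $|T|\le10V_0$.

Let $I_j=(V_{j+1},V_j)$ for $j<i$, and $I_i=(0,V_i)$. For $j\in\mathcal J$
set
\[
 f_j(\tau)=(g^*\mathbf 1_{I_j})\big(r_j^{n-1}(\tau-h_j)\big).
\]
Define $f=f_j(\tau)$ on the disjoint boxes
$\{x'\in r_jY,\ h_j<\tau<2h_j\}$, and $f=0$ elsewhere. Then $f^*\le g^*$ and
$\int f_j\,d\tau=L^{k-1}\delta_j$. Let $u$ be the corresponding solution.

Since $g^*$ is monotone, there is a continuous $\psi_j$ supported in
$(h_j,2h_j)$ with $0\le\psi_j\le L^{1-k}f_j$ and $\int\psi_j=\delta_j/2$.
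Choose a continuous $\omega_j\ge0$ supported in $(4h_j,5h_j)$ with the same
first moment as $\psi_j$. Then $\int\omega_j\le\delta_j/4$. The function
\[
 G_j(\tau)=\int_0^\infty\min\{\tau,\sigma\}\,(\psi_j-\omega_j)(\sigma)\,d\sigma
\]
is $C^2$, with $G_j''=\omega_j-\psi_j$, $|G_j'|\le\delta_j$ and $G_j(0)=0$. It
vanishes for $\tau\ge5h_j$ and satisfies $G_j\ge\delta_j\tau/4$ on $[0,h_j]$.
It is nonnegative, being convex on $[2h_j,\infty)$ and concave on $[0,4h_j]$.

Fix $\chi\in C_c^\infty(Y)$ with $0\le\chi\le1$ and $\chi=1$ on $Y/2$. Put
\[
 w=-\sum_{j\in\mathcal J}G_j(\tau)\chi(x'/r_j),\qquad
 f_0=L^{k-1}\sum_{j\in\mathcal J}\psi_j(\tau)\chi(x'/r_j).
\]
Then $w\le0$, and $w$ vanishes on $\partial\Omega$ and outside $T$. The
function $f_0$ is continuous and $0\le f_0\le f$. Write $D'$ for derivatives
in $x'$ at fixed $\tau$. By \eqref{eq:deltas} and $\delta_j/r_j^2\le L/h_j$,
\[
 w_{\tau\tau}\le L^{1-k}f_0,\qquad |w_\tau|+|x'||D'w_\tau|\le CL,\qquad
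 |D'^2w|\le CL\sum_{5h_j>\tau}\frac\tau{h_j}\le CL.
\]
In the original coordinates,
\[
 D^2w[\xi,\xi]=w_{\tau\tau}(D\tau\cdot\xi)^2+2(D\tau\cdot\xi)\,D'w_\tau\cdot\xi'
 +D'^2w[\xi',\xi']+w_\tau D^2\tau[\xi,\xi].
\]
Let $e=D\tau/|D\tau|$, so that $|e'|\le C|x'|$. Let $A'$ be the restriction
of $D^2w$ to $e^\perp$, and let $a=D^2w[e,e]$. Then $|A'|\le CL$ and
$a\le CL^{1-k}f_0+CL$.

Suppose that $D^2w\in\overline{\Gamma_k}$ at some point. Then
$A'\in\overline{\Gamma_{k-1}}$, so $\sigma_{k-1}(A')\ge0$ and the Newton
tensor $T_{k-2}(A')$ is nonnegative; see \cite[Section~2]{Wang}. With $\zeta$
denoting the off-diagonal block, we obtain at that point
\begin{equation}\label{eq:super}
 \sigma_k(D^2w)=\sigma_k(A')+a\sigma_{k-1}(A')-T_{k-2}(A')[\zeta,\zeta]
 \le C_5(f_0+L^k).
\end{equation}

\smallskip\noindent\emph{Step 3.}
Let $u_1$ solve $F_k[u_1]=L^k\mathbf 1_T$ with zero boundary values. By
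Corollary~\ref{cor:spaces}(iii),
\begin{equation}\label{eq:u1}
 |u_1|\le CLV_0^{1/(kq_*)}d.
\end{equation}
Fix $c_0>0$ with $c_0^kC_5<1$. We claim that $u+u_1\le c_0w$. Otherwise
$u+u_1-c_0w$ has a positive maximum at some $x\in\Omega$. There $w(x)<0$, so
$x\in T$. Also $D^2w(x)\in\overline{\Gamma_k}$, by the definition of
$\Phi_k$. By \eqref{eq:super}, for small $\delta>0$ the matrix
$c_0D^2w(x)+\delta I\in\Gamma_k$ has $\sigma_k$ smaller than $f_0+L^k$ near
$x$. A quadratic polynomial with this Hessian touches $u+u_1$ strictly from
above at $x$. Since $F_k[u+u_1]\ge f_0+L^k$ in $T$, this contradicts the
comparison principle on a small ball.

Let $l=\max\mathcal J$ and $Z=\{x'\in r_lY/2,\ 0<\tau<h_l\}$. By
\eqref{eq:deltas}, $w\le-L\tau/32$ on $Z$. Now fix $V_0$ so small that
\eqref{eq:u1} gives
\[
 u\le-c_0L\tau/64\qquad\text{on }Z.
\]
Hence $\sup|u|/d\ge cL$. Integrating $\partial_nu$ along vertical segments
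gives $\fint_Z|Du|\ge cL$. Since $|Z|=2^{1-n}V_l\ge2^{1-n}t$, we conclude that
$|Du|^{**}(t)\ge cL$. As $L\ge c\Psi_g(t)$, both lower bounds follow.

\smallskip\noindent\emph{Step 4.}
For $1\le q<q_*$, take $g=t^{-1/q}\mathbf 1_E$ with $|E|=t$. Then
$\|g\|_{L^q}=1$ and $\Psi_g(t)=ct^{-1/p}$, where $k/p=1/q-1/q_*$. Letting
$t\to0$ shows that the estimates in Corollary~\ref{cor:spaces}(i) and (ii)
fail for every larger exponent.

Finally let $\sigma>s$. Since $L^{q_*,\sigma}$ is strictly larger than
$L^{q_*,s}$, truncation and scaling give bounded $g_j\ge0$ and numbers
$t_j>0$ with $\|g_j\|_{L^{q_*,\sigma}}\le2^{-j}$ and
$\Psi_{g_j}(t_j)\to\infty$. Let $f^{(j)}$ and $u^{(j)}$ be the densities and
solutions constructed above. The quasi-norm defined with $f^{**}$ is
subadditive after raising to the power $\min\{1,\sigma\}$, so
$f=\sum_jf^{(j)}$ belongs to $L^{q_*,\sigma}$. By
Lemma~\ref{lem:tools}(iii), it has a continuous solution $u$ with zero
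boundary values. Comparison gives $u\le u^{(j)}\le0$ for all $j$. Thus
$\sup|u|/d=\infty$, and $u$ is not Lipschitz on $\overline\Omega$.
\end{proof}

\end{document}
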